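# Gaussian fluctuations of the independence number of sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the average degree $d$ tend to infinity, arbitrarily slowly. We prove that the independence number of $G(n,p)$ is asymptotically normal with variance $(8+o(1))\,n\log^2d/d^3$ whenever this quantity diverges. We prove the same for $G(n,m)$, with variance $(32+o(1))\,n\log^4d/d^4$. This answers questions of Bohman and Hofstad on the extent of concentration in both models, and shows that the exponent $5/4$ in their two-point concentration theorem for $G(n,m)$ is sharp.

## 1. Introduction

Let $\alpha(G)$ be the independence number of $G$. Write $d=np$ for $G(n,p)$ and $d=2m/n$ for $G(n,m)$.

### Previous results

For constant $p$, Matula [15] and Bollobás and Erdős [5] showed that $\alpha(G(n,p))$ is concentrated on two values. For $1/n\ll p\ll1$, Frieze [10] located it to within $o(1/p)$. For large constant $d$, Dani and Moore [8] reduced the error to $O(nd^{-3/2}\sqrt{\log d})$. Ding, Sly and Sun [9] proved bounded fluctuations for random regular graphs of large constant degree.

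The best results on fluctuations in $G(n,p)$ and $G(n,m)$ are due to Bohman and Hofstad [3, 4]; see [1] for a recent overview.

- $\alpha(G(n,p))$ is concentrated on two values if $p\gg(\log n/n)^{2/3}$.
- For $n^{-3/4+\varepsilon}<p=O((\log n/n)^{2/3})$, its concentration interval has length of order $n^{-1}p^{-3/2}\log n$.
- $\alpha(G(n,m))$ is concentrated on two values if $m>n^{5/4+\varepsilon}$.

For smaller $p$, the best upper bound on the fluctuations that we know of is $O(\sqrt{n\log d/d})$, from Talagrand's inequality. Sah and Sawhney (see [3]) obtained a lower bound of order $n^{-1}p^{-3/2}\log d$, but only at some unspecified density in $[p,2p]$.

Bohman and Hofstad [4, §1.2] pose as open problems the extent of concentration of $\alpha(G(n,p))$ for $(\log n)/n<p<n^{-3/4}$, and of $\alpha(G(n,m))$ for $(n\log n)/2<m<n^{5/4}$. They give reasons both for and against two-point concentration in the second range. They note that it is open even to show that $\alpha(G(n,n\log n))$ is not concentrated on an interval of constant length.

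### New results

We settle both problems, with the exact asymptotic variance and the limit law.

**Theorem 1.** Suppose $d=np\to\infty$ and $p=o((\log n/n)^{2/3})$. Then $\alpha=\alpha(G(n,p))$ satisfies
$$\operatorname{Var}\alpha\sim\frac{8n\log^2d}{d^3},\qquad \frac{\alpha-\mathbb E\alpha}{\sqrt{\operatorname{Var}\alpha}}\Rightarrow N(0,1).$$

**Theorem 2.** Suppose $d=2m/n\to\infty$, and let $\alpha=\alpha(G(n,m))$. If $m=o(n^{5/4}\log n)$, then
$$\operatorname{Var}\alpha\sim\frac{32n\log^4d}{d^4},\qquad \frac{\alpha-\mathbb E\alpha}{\sqrt{\operatorname{Var}\alpha}}\Rightarrow N(0,1).$$
If $m=\Omega(n^{5/4}\log n)$ and $m=O(n^{4/3})$, then $\operatorname{Var}\alpha=O(1)$.

The upper restrictions in the two limit theorems say exactly that the displayed variances diverge. We do not treat constant $d$, and we do not compute $\mathbb E\alpha$ to the precision of the fluctuations.

### Method

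Our starting point is the truncation idea of Heiny, Jiang, Pham and Qi [13]. They study the maximum of the Gaussian field $\sqrt r(X_i+X_j)+\sqrt{1-2r}\,Y_{ij}$. For $r>1/3$, atypical values of the vertex variables $X_i$ make the second moment of the number of exceedances blow up. They count an exceedance only when its vertex variables are in their typical range. This preserves the first moment and makes a two-moment argument work.

Here an exceedance is a large independent set $S$, and the vertex variables are the neighbourhoods in $S$ of the outside vertices. In Section 3 we truncate these variables. This locates $\alpha$ to within $O(nd^{-1.98})$, which is accurate enough to show that different clusters of large independent sets overlap little more than random sets do. Two-moment estimates then give the rate at which added edges reduce $\alpha$ (Section 4). Finally, Poincaré inequalities show that, for a fixed number of edges, $\alpha$ is nearly a linear function of the number of two-edge paths (Sections 5 and 6).

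We also use Frieze's combination of a second moment bound with concentration [10], the clustering of large independent sets [7, 11], and Chatterjee's principle that chaos implies superconcentration [6]. The averaging in Section 5 is in the spirit of Benjamini, Kalai and Schramm [2].

## 2. Setup

Let $V=[n]$ and $N=\binom n2$. Let $e_1,e_2,\dots$ be independent uniform pairs of distinct vertices, and let $G_t$ be the multigraph with edges $e_1,\dots,e_t$. Until Section 7, fix $m=m(n)$ with
$$d=2m/n\to\infty,\qquad d=O(n^{1/3}\log n).$$
Let $k$ be the largest integer with $\binom nk\exp(-\frac mN\binom k2)\ge1$, and put
$$\rho=k/n,\qquad L=\log(1/\rho),\qquad \Delta=\lceil L/\rho^2\rceil.$$
Since $\log\binom nj=j(\log(n/j)+1+o(1))$ for $1\ll j\ll n$, we have
$$mk/N=2L+2+o(1),\qquad \rho\sim\frac{2\log d}{d},\qquad L\sim\log d,\qquad n\rho^3=\Omega(1).\tag{1}$$

Define
$$h(e,e')=|e\cap e'|-\frac4n,\qquad Y=\sum_{i<j\le m}h(e_i,e_j).$$
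Thus $Y$ is $\sum_v\binom{\deg v}2$ minus its mean. The kernel $h$ has mean zero in each argument and $\mathbb Eh^2\sim4/n$, so $\operatorname{Var}Y\sim md$. Put
$$c=\rho^3/L,\qquad \sigma^2=mdc^2\sim 32n\log^4d/d^4.$$

**Proposition 3.** For every fixed integer $\omega\ge4000$ and all large $n$,
$$\|\alpha(G_m)-\mathbb E\alpha(G_m)-cY\|_{L^2}\le6\sigma/\sqrt\omega+2\omega+14.$$

Sections 3–6 prove this proposition. Fix $\omega$, and put $\gamma=2\omega+13$ and $J=\omega\Delta$. Implied constants may depend on $\omega$, and $n$ is large. All times $t$ in these sections satisfy $t=m+O(\Delta)$. A probability is *negligible* if it is at most $\exp(-n^{\Omega(1)})$.

We use four scales:
$$\ell_0=n\rho^{1.995},\qquad\lambda=n\rho^{1.99},\qquad\ell=n\rho^{1.98},\qquad\ell_1=n\rho^{4/3}.$$
All are $n^{\Omega(1)}$. In the list $n\rho^2,\ell_0,\lambda,\ell,\ell_1,k$, each term exceeds the previous one by more than any fixed power of $L$. By (1),
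$$e^{-tj/N}=(e^{-2}+o(1))\rho^2\qquad\text{for }j=k+O(\ell_1).\tag{2}$$

Let $K(G)$ be the intersection of all maximum independent sets of $G$, and let $I_W(G)=\mathbf 1\{W\subseteq K(G)\}$. For every pair $e$,
$$\alpha(G+e)=\alpha(G)-I_e(G).\tag{3}$$

## 3. Truncation and clusters

For a vertex set $A$ disjoint from $S$, let $\partial_SA$ be the set of neighbours of $A$ in $S$. Call $S$ *$a$-expanding* if $|\partial_SA|>\gamma|A|$ for every such $A$ with $a\le|A|\le\ell_1$. This is our truncation event.

Call a set *large* if it is independent and has at least $k-2\lambda$ vertices. A graph on a subset of $V$ is *tame* if:

- **(T1)** its independence number is at most $k+\lambda$;
- **(T2)** every large set is $\ell$-expanding;
- **(T3)** any two large sets $S,T$ satisfy $|S\cap T|\le\ell$ or $|T\setminus S|<\ell$.

Induced subgraphs of tame graphs are tame. A tame graph on $V$ is *typical* if its independence number is at least $k-\lambda$.

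**Lemma 4.** The probability that $G_t$ is not typical is negligible.

*Proof.* We may replace the number of edges by a Poisson variable of mean $t$, since conditioning on exactly $t$ edges multiplies probabilities by $O(\sqrt t)$. Pairs are then non-edges independently with probability $e^{-p}$, where $p=t/N$.

Put $\mu_j=\binom nje^{-p\binom j2}$. By (2), $\mu_{j+1}/\mu_j=(e^{-2}+o(1))\rho$ for $j=k+O(\lambda)$. The definition of $k$ gives $\log\mu_k=O(L)$. Hence in this range
$$\log\mu_j=(k-j)(L+O(1))+O(L).\tag{4}$$

*Step 1: the truncation event.* Fix $S$ with $k-2\lambda\le|S|\le k+\lambda$, and a disjoint set $A$ of size $a\le\ell_1$. By (2) and $p|S|\le3L$,
$$\mathbb P(|\partial_SA|\le\gamma a)\le\sum_{b\le\gamma a}\frac{(|S|pa)^b}{b!}e^{-pa(|S|-b)}\le(e^3L^\gamma\rho^2)^a.$$
There are at most $(en/a)^a$ choices of $A$. For $a\ge\ell_0$, the product of these two bounds is at most $e^{-2a}$. Summing over sizes gives
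$$\mathbb P(S\text{ is not }a\text{-expanding})\le e^{-a}\qquad(a\ge\ell_0).\tag{5}$$
This event is independent of the edges inside $S$.

*Step 2: overlaps.* Let $k-2\lambda\le j\le k$. Given that a fixed $j$-set is independent, the expected number of independent $j$-sets meeting it in $i$ vertices is
$$\nu_i=\binom ji\binom{n-j}{j-i}e^{-p(\binom j2-\binom i2)}.$$
Thus $\nu_i/\mu_j$ is a hypergeometric probability times $e^{p\binom i2}$. In particular,
$$\sum_{i\le10n\rho^2}\nu_i\le\mu_j\exp(O(Ln\rho^3)).\tag{6}$$
Write $i=xk$ and $j-i=yk$. The hypergeometric probability is at most $\binom ji(j/n)^i$. This gives the first bound below, and (2) gives the second:
$$\nu_i\le\mu_j\big(e\rho x^{-1}e^{x(L+2)}\big)^i,\qquad \nu_i\le\big(O(\rho)\,y^{-2}e^{y(L+2)}\big)^{j-i}.$$
Both bases are log-convex. Checking endpoints, the first is at most $1/e$ for $x\in[10\rho,3/4]$, and the second is at most $1/e$ for $y\in[\rho^{1/3}/2,1/4]$. Therefore
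$$\nu_i\le\mu_je^{-i}\quad(10n\rho^2\le i\le\tfrac34k),\qquad \nu_i\le e^{-(j-i)}\quad(\tfrac34k<i\le j-\tfrac12\ell_1).\tag{7}$$

*Step 3: tameness.* By (4), (T1) fails with negligible probability, and the expected number of large sets of size at most $k+\lambda$ is at most $e^{3\lambda L}$. Since $\lambda L=o(\ell)$, (5) gives (T2).

Take $j=\lceil k-2\lambda\rceil$. By (7), the expected number of pairs of independent $j$-sets with overlap in $[\ell/2,\,j-\ell_1/2]$ is at most $n\mu_j^2e^{-\ell/2}$, which is negligible. Suppose there is no such pair. Passing to $j$-subsets shows that any large $S,T$ satisfy $|S\cap T|\le\ell/2+6\lambda\le\ell$ or $|T\setminus S|\le\ell_1$. In the second case,
$$|\partial_S(T\setminus S)|\le|S\setminus T|\le|T\setminus S|+3\lambda,$$
so (T2) forces $|T\setminus S|<\ell$. This proves (T3).

*Step 4: the truncated second moment.* Take $j=\lceil k-\lambda/2\rceil$, and let $X$ count the $\ell_0$-expanding independent $j$-sets. By (5), $\mathbb EX\ge\mu_j/2$.

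Suppose $S$ is counted and $T$ is an independent $j$-set with $|T\setminus S|\le\ell_1$. Expansion forces $|T\setminus S|<\ell_0$, so there are at most $(en/\ell_0)^{2\ell_0}\le\mu_j$ such sets $T$. By (6) and (7),
$$\mathbb EX^2\le\mu_j\Big(\mu_j+\sum_{i\le j-\ell_1}\nu_i\Big)\le\mu_j^2\exp(O(Ln\rho^3)).$$
Hence $\mathbb P(\alpha\ge j)\ge\exp(-O(Ln\rho^3))$.

Under vertex exposure, $\alpha$ is 1-Lipschitz and the event $\alpha\ge j$ is certified by $j$ coordinates. Talagrand's inequality [14, Theorem 2.29] therefore gives
$$\mathbb P(\alpha\ge j)\,\mathbb P(\alpha\le j-x)\le e^{-x^2/(4j)}\qquad(x\ge0).$$
Take $x=\lambda/2$. Then $x^2/(4j)\ge n\rho^{2.98}/16$, which is $n^{\Omega(1)}$ and much larger than $Ln\rho^3$. So $\mathbb P(\alpha<k-\lambda)$ is negligible. ∎

In a tame graph, (T3) shows that $|S\cap T|>\ell$ is an equivalence relation on large sets. Its classes are called *clusters*. In each cluster fix a largest member, its *representative*. The size of the representative is the *height* of the cluster. A *top* cluster has height $\alpha$.

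**Lemma 5.** Let $S$ represent a cluster in a tame graph. There are sets $Q\subseteq S\subseteq U$ with $|U\setminus S|\le\ell$ and $|S\setminus Q|\le\gamma\ell$ such that every member $T$ with $|T|>|S|-\gamma$ satisfies
$$T\subseteq U,\qquad |Q\setminus T|\le|S|-|T|.$$

We call $Q$ the *core* and $U$ the *hull*. Every largest member of the cluster contains the core.

*Proof.* The function $\delta(A)=|\partial_SA|-|A|$ is submodular. If $T$ is a member and $A\subseteq T\setminus S$, then $\delta(A)\ge0$, since otherwise $(S\setminus\partial_SA)\cup A$ would be a member larger than $S$. Also $\delta(T\setminus S)\le|S|-|T|$.

So if $A'=T\setminus S$ with $|T|>|S|-\gamma$, then for every $A$ disjoint from $S$,
$$\delta(A\cup A')\le\delta(A)+\delta(A')-\delta(A\cap A')\le\delta(A)+\gamma-1.$$
Build the union $A^*$ of all these sets $A'$ one at a time, skipping sets that add no new vertex. Every partial union $A$ has $|\partial_SA|\le\gamma|A|$, so $|A|\notin[\ell,2\ell]$ by (T2). Each step adds fewer than $\ell$ vertices. Hence $|A^*|<\ell$ and $|\partial_SA^*|\le\gamma\ell$.

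Put $U=S\cup A^*$ and $Q=S\setminus\partial_SA^*$. Then
$$|Q\setminus T|\le|S\setminus T|-|\partial_S(T\setminus S)|\le|S\setminus T|-|T\setminus S|=|S|-|T|.\qquad∎$$

## 4. Adding edges

We first show that $\alpha$ drops about once every $\Delta$ edges.

**Lemma 6.** Let $1\le b\le2\omega$ be an integer, and let $D=\alpha(G_t)-\alpha(G_{t+b\Delta})$. Then:

(a) $\|D\|_{L^2}\le b+13$, and $\mathbb E[D\mid G_t]\le b+13$ with probability $1-O(\rho^{10})$;

(b) $\mathbb ED\ge b-2$.

*Proof of (a).* Put $s=b+12<\gamma$ and $M=\lceil\rho^{-b-1}\rceil$. A typical graph $G$ is *rich* if it has at least $M$ clusters of height at least $\alpha(G)-s$, and *poor* otherwise.

Fix an $s$-set $W$. Let $\mathcal B$ be the event that $G_t$ is poor and some maximum independent set contains $W$. By symmetry,
$$\mathbb P(\mathcal B)\ge(\rho/2)^s\,\mathbb P(G_t\text{ is poor}).$$
On $\mathcal B$, remove $W$ from such a set to obtain a large set $T$ in the tame graph $H=G_t-W$. Distinct clusters of $H$ lie in distinct clusters of $G_t$. So fewer than $M$ clusters of $H$ have height at least $|T|=\alpha(G_t)-s$, and the cluster of $T$ is among the $M$ highest in $H$. Its height is at most $|T|+s$. By Lemma 5, $W$ has at most $s$ neighbours in its core.

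Every core has at least $q=\lceil k-(\gamma+1)\ell\rceil$ vertices. By (2), the probability that $W$ has at most $s$ neighbours in a fixed $q$-set disjoint from $W$ is at most
$$\sum_{i\le s}\binom qi\Big(\frac{ts}N\Big)^i\Big(1-\frac{s(q-i)}N\Big)^{t-i}=O(L^s\rho^{2s}).$$
Given $H$, the law of the edges meeting $W$ is invariant under permutations of $V\setminus W$. The same bound therefore holds for a $q$-set chosen as a function of $H$. Thus $\mathbb P(\mathcal B)=O(ML^s\rho^{2s})$, and
$$\mathbb P(G_t\text{ is poor})=O(L^s\rho^{11})=O(\rho^{10}).$$

Now condition on a rich $G_t$, and take $M$ representatives of size at least $\alpha(G_t)-s$. Each stays independent through the next $b\Delta$ edges with probability $(1+o(1))\rho^b$. Their overlaps are at most $\ell$. So the probability that two of them both stay independent is at most the product of their probabilities times $\exp(O(\Delta\ell^2/n^2))=1+O(\rho)$. The expected number of survivors is $\Omega(1/\rho)$, and Chebyshev's inequality gives $\mathbb P(D>s\mid G_t)=O(\rho)$.

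For any typical $G_t$, the drop $D$ is at most the number of new edges inside a fixed maximum independent set. This number is binomial with mean $O(L)$, so $\mathbb E[D^4\mid G_t]=O(L^4)$. By Cauchy–Schwarz, $\mathbb E[D^2\mid G_t]$ is at most $s^2+o(1)$ on rich graphs and is $O(L^2)$ on poor graphs. Both claims follow.

*Proof of (b).* Put $\varepsilon=1/b$ and now let $M=\lceil\rho^{-1-\varepsilon/2}\rceil$. Let $\mathcal E_v$ be the event that $G_t-v$ has $M$ maximum independent sets, of size in $[k-\lambda,k+\lambda]$, with pairwise overlaps at most $\ell$.

The multigraph $G_t-v$ determines $\deg v$, and given this multigraph the neighbours of $v$ are independent and uniform. With probability $1-o(1)$ we have $|\deg v-d|\le d^{2/3}$. Suppose this and $\mathcal E_v$ hold. By (1), $v$ has no neighbour in a given one of the $M$ sets with conditional probability $(e^{-2}+o(1))\rho^2$. It has no neighbour in the union of two of them with conditional probability $O(\rho^4)$.

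If $v$ has no neighbour in one of the sets, then $v\in K(G_t)$. Since $M\rho^2\to0$, Bonferroni's inequality shows that this has conditional probability $\Omega(M\rho^2)$. But $\mathbb P(v\in K(G_t))\le\mathbb E\alpha(G_t)/n=O(\rho)$. Hence
$$\mathbb P(\mathcal E_v)=O(1/(M\rho))+o(1)=o(1).$$

If a typical graph has $2M$ top clusters, at most $2\alpha$ vertices lie in more than $M$ of their $2M$ representatives. The event $\mathcal E_v$ holds for every other vertex $v$. So with probability $1-o(1)$, $G_t$ has fewer than $2M$ top clusters.

If $\alpha$ does not drop during the next $\lfloor(1+\varepsilon)\Delta\rfloor$ edges, the core of some top cluster receives no edge. This has probability $O(M\rho^{1+\varepsilon})+o(1)=o(1)$. Applying this to $b-1$ consecutive windows of that length gives $\mathbb ED\ge b-1-o(1)$. ∎

Next we show that a given cluster is far from optimal after $J$ more edges.

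**Lemma 7.** Let $J\le j\le2J$. Let $S$ be a random set such that $(G_t,S)$ is independent of $e_{t+1},e_{t+2},\dots$. With probability $1-O(\rho^{10})$ the following holds: if $S$ is large in $G_t$, then every independent set $T$ of $G_{t+j}$ with $|T|\ge\alpha(G_{t+j})-10$ has $|S\cap T|\le\ell$.

*Proof.* Condition on $(G_t,S)$, with $G_t$ typical and $S$ large. Put $\Lambda=J\rho^2\ge\omega L$ and $D=\alpha(G_t)-\alpha(G_{t+2J})$.

Expose the $2J$ new edges in order. Let $G^{(i)}$ be $G_{t+2J}$ with $e_i$ omitted. By (3), the increment of the Doob martingale of $D$ at $e_i$ is $\psi_i$ minus its conditional mean given the earlier edges, where
$$\psi_i=\mathbb P\big(e_i\subseteq K(G^{(i)})\mid e_1,\dots,e_i\big)\in[0,1].$$
That conditional mean is at most $2\rho^2$, because $|K(G^{(i)})|\le\alpha(G_t)$. Using $e^\theta-1-\theta\le\theta^2$ for $0\le\theta\le1$, we get
$$\mathbb E\big[e^{\theta(D-\mathbb E[D\mid G_t])}\mid G_t\big]\le e^{4\theta^2\Lambda}.$$
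With $\theta=1/40$, a deviation above $\Lambda/5$ has probability at most $e^{-\Lambda/400}\le\rho^{10}$. By Lemma 6(a), with overall probability $1-O(\rho^{10})$,
$$D\le\Lambda/5+2\omega+13.\tag{8}$$

Let $\mathcal C$ be the cluster of $S$ in $G_t$. Let $z_i$ be the largest size of a member of $\mathcal C$ that is independent in $G_{t+i}$, with $z_i=-\infty$ if there is none. If $z_i$ is finite and $G_{t+i}$ is tame, the surviving members form a cluster of $G_{t+i}$. The next edge falls in its core with probability at least $\rho^2/2$, and then $z_{i+1}\le z_i-1$.

By Lemma 4 and Chernoff's bound for $\mathrm{Bin}(J,\rho^2/2)$, it follows that $z_J\le\alpha(G_t)-\Lambda/4$, except with probability $e^{-\Lambda/16}+O(\rho^{10})=O(\rho^{10})$. Since $\Lambda\to\infty$, (8) then gives $z_j<\alpha(G_{t+j})-10$. When $G_{t+j}$ is typical, every $T$ in the statement is therefore large in $G_t$ and outside $\mathcal C$. ∎

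## 5. Local functions

For a function $F$ of multigraphs on $V$, define
$$(PF)(G)=\frac1J\sum_{j=J}^{2J-1}\mathbb E\,F(G+j\text{ independent uniform edges}),\qquad \|F\|_t=\|(PF)(G_t)\|_{L^2}.$$
Put $\nabla_eF(G)=F(G+e)-F(G)$. The operator $P$ commutes with $\nabla_e$ and with relabelling of the vertices.

Call $w\in W$ *idle for $W$ in $G$* if $\alpha(G-X-w)=\alpha(G-X)$ for all $X\subseteq W$. Call $W$ *essential* in $G$ if it has no idle vertex. A function $F=O(1)$ is *$W$-local* if it depends only on the numbers $\alpha(G)-\alpha(G-X)$ for $X\subseteq W$, and vanishes unless $W$ is essential. For example, $I_W$ is $W$-local.

**Lemma 8.** If $F$ is $W$-local, then $\nabla_eF$ is $(W\cup e)$-local.

*Proof.* For $e=xy$,
$$\alpha((G+e)-X)=\max\{\alpha(G-X-x),\ \alpha(G-X-y)\}.$$
This gives the required dependence. Suppose $w$ is idle for $W\cup e$ in $G$. If $w\in e$, then $\alpha((G+e)-X)=\alpha(G-X)$ for all $X\subseteq W$, so $F(G+e)=F(G)$. If $w\notin e$, then $w$ is idle for $W$ in both $G$ and $G+e$, so both values vanish. ∎

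**Lemma 9.** If $F$ is $W$-local and $r=|W|\le5$, then $\|F\|_t=O(\rho^{0.99r})$.

*Proof.* Let $G,G'$ be conditionally independent extensions of $G_t$ by $j,j'\in[J,2J)$ edges. Expanding the square in $\|F\|_t^2$, it suffices to prove
$$\mathbb P(W\text{ is essential in both }G\text{ and }G')=O((\ell/n)^r).\tag{9}$$
We may restrict to the event that $G$ and $G'$ are typical.

Let $H$ be one of these graphs with at most five vertices deleted. Among its clusters of height at least $\alpha(H)-5$, select the six highest, or all of them if there are fewer. Let $U(H)$ be the union of their hulls. Let $Z(H)$ be the set of vertices in at least two of these hulls. By Lemma 5, $|Z(H)|=O(\ell)$. We claim that
$$\alpha(H-B)=\alpha\big(H-(B\cap U(H))\big)\quad\text{if }|B|\le5\text{ and }B\cap Z(H)=\emptyset.\tag{10}$$
Let $T$ be a maximum independent set of the graph on the right, so $|T|\ge\alpha(H)-5$. If its cluster is selected, then $T\subseteq U(H)$, so $T$ avoids $B$. Otherwise six clusters of height at least $|T|$ are selected. The set $B$ meets at most five of their hulls, so one of their representatives avoids $B$. This proves (10).

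For $|R|\le5$, put
$$\Gamma(R)=\bigcup_{X,X'\subseteq R}\Big(Z(G-X)\cup Z(G'-X')\cup\big(U(G-X)\cap U(G'-X')\big)\Big).$$
We show that an $r$-set $W$ that is essential in both graphs can be ordered so that each vertex lies in $\Gamma(R)$, where $R$ is the set of its predecessors.

Start with $W_0=\emptyset$. While some vertex of $W\setminus W_0$ lies in $Z(G-X)\cup Z(G'-X)$ for some $X\subseteq W_0$, append it to $W_0$. When this stops, take any $w\in W\setminus W_0$. As $w$ is not idle in $G$, there are $X\subseteq W_0$ and $B\subseteq W\setminus W_0$ with
$$\alpha(G-X-B-w)<\alpha(G-X-B).$$
Applying (10) in $G-X$ to $B$ and to $B\cup\{w\}$ shows that $w\in U(G-X)$. Similarly $w\in U(G'-X')$ for some $X'\subseteq W_0$. So the remaining vertices all lie in $\Gamma(W_0)$ and may be appended in any order.

Call $R$ *bad* if $|U(G-X)\cap U(G'-X')|>108\ell$ for some $X,X'\subseteq R$. For fixed $R$, apply Lemma 7 to the extension $G'$, with $S$ running over the $O(1)$ selected representatives of the graphs $G-X$. The selected representatives of $G'-X'$ have size at least $\alpha(G')-10$. Hence, with probability $1-O(\rho^{10})$, for all $X,X'\subseteq R$ each of the at most 36 pairs of hulls meets in at most $3\ell$ vertices. So a fixed $R$ is bad with probability $O(\rho^{10})$.

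If $W$ is not bad, then $|\Gamma(R)|=O(\ell)$ for all $R\subseteq W$. The ordering above shows that only $O(\ell^r)$ sets of size $r$ are essential in both graphs and not bad. The expected number of $r$-sets essential in both graphs is therefore $O(\ell^r+n^r\rho^{10})=O(\ell^r)$. By symmetry, (9) follows. ∎

We need a Poincaré inequality. Let $\tau$ be an involution of $V$, and suppose $F\circ\tau=-F$. Then, with $e$ a uniform pair,
$$\|F\|_t^2\le\frac t4\,\mathbb E_e\|\nabla_eF-\nabla_{\tau e}F\|_{t-1}^2.\tag{11}$$
To see this, replace each $e_i$ by $\tau^{\xi_i}e_i$, where the $\xi_i$ are independent fair bits. This preserves the law of $G_t$. Given the $e_i$, the resulting value $g(\xi)$ of $PF$ changes sign when all bits are flipped, so it has mean zero. The Poincaré inequality on the cube gives $\mathbb Eg^2\le\frac14\sum_i\mathbb E(g(\xi)-g(\xi^{i}))^2$, where $\xi^i$ has bit $i$ flipped. Averaging over the $e_i$ gives (11).

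Write $\overline F$ for the average of $F\circ\pi$ over all permutations $\pi$ of $V$.

**Lemma 10.** If $F$ is $W$-local and $|W|=3$, then $\|F-\overline F\|_t=O(\rho^{3.4})$.

*Proof.* Let $\tau$ swap $W$ with a disjoint triple and fix all other vertices. Apply (11) to $F-F\circ\tau$. Only pairs $e$ meeting $W\cup\tau W$ contribute.

For the $O(n)$ such pairs with an end outside $W\cup\tau W$, each of the four resulting terms is local on four or five vertices. For the other $O(1)$ pairs, each term is local on three to five vertices. By Lemma 9 and (1),
$$\|F-F\circ\tau\|_t^2=O\big(d\rho^{7.92}+(d/n)\rho^{5.94}\big)=O(\rho^{6.8}).$$
The function $F\circ\pi$ depends on $\pi$ only through the restriction of $\pi^{-1}$ to $W$. So for all but an $O(1/n)$ fraction of permutations, it equals $F\circ\tau$ for such a $\tau$. The remaining permutations contribute $O(\rho^{2.97}/n)=O(\rho^5)$. ∎

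## 6. Proof of Proposition 3

We write $12$ for the pair $\{1,2\}$, and so on.

**Lemma 11.** We have
$$\|\nabla_{15}I_{12}\|_t\le(1+13/\omega+o(1))\,c,\qquad -\mathbb E(P\nabla_{15}I_{12})(G_t)\ge(1-2/\omega-o(1))\,c.$$

*Proof.* Let $G$ be typical, let $K=K(G)$, and put $\kappa(G)=\binom{|K|}2/N$. If $G$ has one top cluster, then $K$ contains its core and $|K|\sim k$. Otherwise $|K|\le\ell$.

Take distinct vertices $u,v,x$. If $u,x\in K$, then adding $ux$ lowers $\alpha$. Deleting $u$ from an old maximum independent set then gives a new one, so $u\notin K(G+ux)$. In every other case $\alpha$ is unchanged and $K(G+ux)\supseteq K$. Hence
$$\nabla_{ux}I_{uv}=-I_{\{u,v,x\}}+E_{uvx},\qquad E_{uvx}\in\{0,1\}.$$
If $E_{uvx}=1$, then $\alpha$ is unchanged. In that case $u\in K$, since a maximum independent set avoiding $u$ would survive. It follows that $v,x\notin K$, and that every maximum independent set contains $v$ or $x$.

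We count these triples. If there is one top cluster, then $v$ and $x$ lie in its hull but outside its core, giving $O(k\ell^2)$ triples. Otherwise there are at most $\ell$ choices of $u$ and $O(k^2)$ choices of $(v,x)$. Indeed, a fixed maximum independent set contains one of $v,x$, and a fixed maximum independent set avoiding that vertex contains the other. In both cases the average of $E_{uvx}$ over all triples is $O(k^2\ell/n^3)=O(\rho^{3.98})$.

The average of $I_{\{u,v,x\}}$ is $\kappa\cdot(|K|-2)/(n-2)$. By the dichotomy for $|K|$, uniformly on typical graphs,
$$\overline{\nabla_{15}I_{12}}=-(1+o(1))\rho\kappa+O(\rho^{3.98}).\tag{12}$$

By (3), the sum defining $P\kappa$ telescopes:
$$(P\kappa)(G_t)=J^{-1}\,\mathbb E[\alpha(G_{t+J})-\alpha(G_{t+2J})\mid G_t].$$
Lemma 6 with $b=\omega$ gives $\|\kappa\|_t\le(\omega+13)/J$ and $\mathbb E(P\kappa)(G_t)\ge(\omega-2)/J$. Also $\rho/\Delta\sim c$ and $\rho^{3.4}=o(c)$.

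The first claim now follows from (12) and Lemmas 4 and 10. The second follows from (12) and Lemma 4, because averaging over permutations preserves expectations. ∎

Put $f=(P\alpha)(G_m)$. By Lemma 6 with $b=2\omega$,
$$\|\alpha(G_m)-f\|_{L^2}\le2\omega+13.\tag{13}$$

**The variance of $f$.** Let $w_j$ be the variance of the order-$j$ part of the Hoeffding decomposition of $f$ in $e_1,\dots,e_m$. By symmetry $\mathbb E[f\mid e_i]$ is constant, so $w_1=0$. Writing $\operatorname{Var}_i$ for variance in $e_i$ alone, (3) gives
$$\operatorname{Var}f\le\frac12\sum_jjw_j=\frac12\sum_i\mathbb E\operatorname{Var}_if=\frac m4\,\mathbb E_{e,e'}\|I_e-I_{e'}\|_{m-1}^2.$$
By Lemma 9, intersecting pairs $e,e'$ contribute $O(m\rho^{3.96}/n)=o(1)$. Thus, with $F=I_{12}-I_{34}$,
$$\operatorname{Var}f\le\frac m4\|F\|_{m-1}^2+o(1).$$

Apply (11) with $\tau=(1\,3)(2\,4)$. The $4(n-4)$ pairs with exactly one end in $\{1,2,3,4\}$ contribute equally. Lemmas 8 and 9 bound the contribution of the pairs inside this set. Since $mn/N\sim d$,
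$$\|F\|_{m-1}^2\le(1+o(1))\,d\,\|\nabla_{15}F-\nabla_{35}F\|_{m-2}^2+O(m\rho^{3.96}/N).$$
Now
$$\nabla_{15}F-\nabla_{35}F=\nabla_{15}I_{12}+\nabla_{35}I_{34}-\nabla_{15}I_{34}-\nabla_{35}I_{12}.$$
Lemma 11 bounds each of the first two terms. The last two are local on four vertices, so they have norm $O(\rho^{3.96})=o(c)$. Finally $m^2\rho^{3.96}/N=O(d^2\rho^{3.96})=o(1)$. Therefore
$$\operatorname{Var}f\le(1+13/\omega+o(1))^2\sigma^2+o(1).\tag{14}$$

**The covariance of $f$ and $Y$.** Let $\varphi(i)$ be the mean of $f$ given $|e_1\cap e_2|=i$. Since $\mathbb Eh=0$,
$$\operatorname{Cov}(f,Y)=\binom m2\sum_{i=1}^2\mathbb P(|e_1\cap e_2|=i)\,(i-4/n)\,(\varphi(i)-\varphi(0)).$$
Adding an edge cannot increase $\alpha$, so $\varphi(2)\ge\varphi(0)$. To compute $\varphi(1)-\varphi(0)$, compare adding the edges $15,12$ with adding $35,12$. Adding $15$ alone or $35$ alone gives the same mean. So by (3) and Lemmas 9 and 11,
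$$\varphi(1)-\varphi(0)=\mathbb E\big[P(\nabla_{35}I_{12}-\nabla_{15}I_{12})(G_{m-2})\big]\ge(1-2/\omega-o(1))\,c.$$
Since $\binom m2\mathbb P(|e_1\cap e_2|=1)\sim md$,
$$\operatorname{Cov}(f,cY)\ge(1-2/\omega-o(1))\sigma^2.\tag{15}$$

Combining (14), (15) and $\operatorname{Var}(cY)\sim\sigma^2$ gives
$$\operatorname{Var}(f-cY)\le\big(30/\omega+169/\omega^2+o(1)\big)\sigma^2+o(1)\le36\sigma^2/\omega+1.$$
With (13), this proves Proposition 3. ∎

## 7. Proofs of the theorems

### Proof of Theorem 2

We use Hall's central limit theorem for degenerate U-statistics [12, Theorem 1]. For a symmetric kernel $h$ with mean zero in each argument, put $g(x,y)=\mathbb E[h(e_1,x)h(e_1,y)]$. The theorem states that $Y/\sqrt{\operatorname{Var}Y}\Rightarrow N(0,1)$ provided
$$\frac{\mathbb Eg(e_1,e_2)^2+m^{-1}\mathbb Eh(e_1,e_2)^4}{(\mathbb Eh(e_1,e_2)^2)^2}\to0.$$
In our case $\operatorname{Cov}(\mathbf 1_{u\in e_1},\mathbf 1_{v\in e_1})=\beta(\mathbf 1_{u=v}-1/n)$ with $\beta\sim2/n$, so $g=\beta h$. Also $\mathbb Eh^4=O(1/n)$. The ratio is therefore $O(1/n+n/m)=o(1)$.

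If $\sigma\to\infty$, let $n\to\infty$ and then $\omega\to\infty$ in Proposition 3. This gives
$$\|\alpha(G_m)-\mathbb E\alpha(G_m)-cY\|_{L^2}=o(\sigma).$$
So $\alpha(G_m)$ is asymptotically normal with variance $(1+o(1))\sigma^2$. If $\sigma=O(1)$, the proposition gives $\operatorname{Var}\alpha(G_m)=O(1)$. These two cases correspond to $m=o(n^{5/4}\log n)$ and $m=\Omega(n^{5/4}\log n)$.

It remains to remove repeated edges. Let $\mathbf t$ be the first time at which $m$ distinct edges have appeared. The simple graph underlying $G_{\mathbf t}$ is $G(n,m)$. We have $\mathbf t-m=\sum_{i<m}\zeta_i$, where the $\zeta_i$ are independent and $\mathbb P(\zeta_i\ge r)=(i/N)^r$ for $r\ge1$.

Each of the first six moments of $\zeta_i$ is $O(m/N)$. Hence $t_0=\lfloor\mathbb E\mathbf t\rfloor=m+O(d^2)\sim m$, and expanding the sixth moment gives $\mathbb E(\mathbf t-t_0)^6=O(d^6)$.

Use Sections 2–6 with $t_0$ in place of $m$, so that $\Delta\sim d^2/(4\log d)$. If $|\mathbf t-t_0|\le\Delta$, then
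$$|\alpha(G_{\mathbf t})-\alpha(G_{t_0})|\le\alpha(G_{t_0-\Delta})-\alpha(G_{t_0+\Delta}),$$
and the right side has $L^2$ norm at most 15 by Lemma 6. Otherwise the difference is at most $|\mathbf t-t_0|$, and
$$\mathbb E\big[(\mathbf t-t_0)^2;\ |\mathbf t-t_0|>\Delta\big]=O(d^6/\Delta^4)=o(1).$$
Thus $\|\alpha(G_{\mathbf t})-\alpha(G_{t_0})\|_{L^2}=O(1)$, and both conclusions pass from $G_{t_0}$ to $G(n,m)$. ∎

### Proof of Theorem 1

Now let $\mathbf t$ be Poisson with mean $-N\log(1-p)$, independent of the edges. The simple graph underlying $G_{\mathbf t}$ is $G(n,p)$. Put $m=\lfloor\mathbb E\mathbf t\rfloor$, so that $2m/n\sim np$, and put $s=\sqrt m/\Delta$. By (1),
$$s^2\sim8n\log^2d/d^3\to\infty,\qquad\sigma=o(s).$$

The event $|\mathbf t-m|>m^{2/3}$ has negligible probability. Proposition 3 and Lemma 6 hold for every sequence of base times satisfying the assumptions of Section 2. They therefore hold uniformly over base times $t$ with $|t-m|\le m^{2/3}$. The corresponding values $\Delta(t)$ and $\sigma(t)$ are uniformly asymptotic to $\Delta$ and $\sigma$.

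Write $a(t)=\mathbb E\alpha(G_t)$. For these $t$ and each fixed $\omega$,
$$\operatorname{Var}\alpha(G_t)=O(\sigma^2+1)=o(s^2),\qquad \omega-2\le a(t)-a(t+\omega\Delta(t))\le\omega+13.$$
Cut the interval between $m$ and $t$ into consecutive windows of this form, and use the monotonicity of $a$ on the last, incomplete window. This gives
$$\Big|a(t)-a(m)+\frac{t-m}\Delta\Big|\le\frac{14}\omega\cdot\frac{|t-m|}\Delta+O(\omega).$$
Conditioning on $\mathbf t$, we obtain
$$\Big\|\alpha(G_{\mathbf t})-a(m)+\frac{\mathbf t-m}\Delta\Big\|_{L^2}\le(14/\omega+o(1))\,s.$$
Since $\omega$ is arbitrary, the left side is $o(s)$. The variable $(\mathbf t-m)/\Delta$ is asymptotically normal with variance $(1+o(1))s^2$, and the theorem follows. ∎
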